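\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\BC}{{\mathbb C}}
\newcommand{\BN}{{\mathbb N}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\RU}{{\mathrm U}}
\newcommand{\Ad}{{\mathrm{Ad}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Lie}{{\mathrm{Lie}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SO}{{\mathrm{SO}}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ve}{\mathbf e}
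\newcommand{\vv}{\mathbf v}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\qaq}{\quad\textrm{and}\quad}

\theoremstyle{plain}
\newtheorem{thmd}{Theorem}[section]
\newtheorem{prpd}[thmd]{Proposition}
\newtheorem{lemd}[thmd]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thmd]{Definition}
\newtheorem{exampled}[thmd]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Archimedean modular symbols]{Cohomological induction from Lie pairs and archimedean modular symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen, Sun and Wang have begun a smooth representation theory of Lie pairs, aimed at cohomological induction and automorphic forms. We study the archimedean modular symbols of smooth cohomologically induced representations along an arbitrary reductive subgroup. We prove the non-vanishing hypothesis for all unitary cohomological representations in their lowest degree, and for tempered ones in every degree. In the lowest degree we also evaluate the archimedean period integral exactly: up to explicit factors, it is the degree of a morphism of algebraic varieties.
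\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The non-vanishing hypothesis at infinity asks that the archimedean component of a period be nonzero on the vector selected by relative Lie algebra cohomology. Cohomological interpretations of special values of $L$-functions depend on it. In this paper we prove it for an arbitrary reductive subgroup, in the two situations of Theorem \ref{thm:main}, and we compute the archimedean period in the first of them (see Theorem \ref{thm:exact}).

\subsection{Lie pairs and cohomological representations}
Chen, Sun and Wang \cite{CSW2} identify Lie pairs $(\q,L)$, where $L$ need not be compact, with formal Lie groups. Their purpose is a smooth theory of cohomological induction and relative Lie algebra cohomology that applies to automorphic forms (see also \cite{CSW1,CSW3}). Modular symbols are a basic place where the topology matters. An automorphic period is continuous on smooth vectors, and the multiplicity one theorems that identify it concern continuous functionals, whereas Zuckerman's construction provides only a Harish-Chandra module.

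We fix the following notation. Let $G_\BC$ be a connected complex reductive group with a compact real form $G_c$, and let $\theta$ be an algebraic involution preserving $G_c$. Write $g\mapsto g^*$ for the antiholomorphic anti-automorphism that is the inversion on $G_c$. Let $\g=\fk\oplus\p$ be the eigenspace decomposition of $\theta$, and put
\[
\fk_0:=\fk\cap\Lie(G_c)\qaq \p_0:=\p\cap \mathrm i\,\Lie(G_c).
\]
Let $G$, $K$ and $K_\BC$ be the connected subgroups with Lie algebras $\fk_0\oplus\p_0$, $\fk_0$ and $\fk$. A bar denotes the conjugation of $\g$ with respect to $\Lie(G)$.

Finite-dimensional representations of complex reductive groups are assumed to be algebraic, and they carry inner products, linear in the first variable, that are invariant under the compact real form. Thus $\p_0$ acts by self-adjoint operators. The inner product on $\g$ is chosen so that $\theta$ is unitary and the conjugation is anti-unitary.

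Let $\q=\fl\oplus\fu$ be a $\theta$-stable parabolic subalgebra, where $\fl$ and $\fu$ are the zero eigenspace and the sum of the positive eigenspaces of an element of $\mathrm i\fk_0$. Let $Q\subset G_\BC$ be the corresponding subgroup and put $L:=G\cap Q$, so that $(\q,L)$ is a Lie pair. Set
\[
R:=\dim(\fu\cap\p)\qaq S:=\dim(\fu\cap\fk).
\]
A character $\nu$ of $Q$ is \textbf{dominant} if some irreducible representation $F_\nu$ of $G_\BC$ has a unit vector $\ve_\nu$ on which $Q$ acts by $\nu$. An example is the determinant $\delta$ of $Q$ on $\fu$.

Fix a dominant character $\lambda$ whose differential vanishes on $\fl\cap\p$, and put $F:=F_\lambda$. Cohomological induction from $(\q,L)$ gives the irreducible unitarizable $(\g,K)$-module $A_\q(\lambda)$. Write $\pi$ for the Fr\'echet space of smooth vectors of the associated unitary representation. We use the following facts from \cite{VZ}, \cite{Vo} and \cite[Chapters III and VI]{BW}.
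\begin{itemize}
\item Every irreducible unitary representation with nonzero $(\g,K)$-cohomology, with coefficients in an irreducible representation of $G_\BC$, arises in this way. It is tempered exactly when $\q$ can be chosen to be a Borel subalgebra.
\item The representation $\pi$ contains with multiplicity one the irreducible $K$-module $\tau$ that has a unit vector $\vv$ on which $K_\BC\cap Q$ acts by $\lambda\cdot\det_{\fu\cap\p}$. It is the lowest $K$-type.
\item Let $\varepsilon$ be a unit vector of $\wedge^R(\fu\cap\p)$. For $\eta\in(\wedge^j(\fl\cap\p))^{K\cap L}$, let
\be\label{eq:omega}
\omega_\eta:\ \wedge^{R+j}\p\otimes F\rightarrow\tau
\ee
be the adjoint of the $K$-homomorphism with $\vv\mapsto(\varepsilon\wedge\eta)\otimes\ve_\lambda$. Then
\[
\mathrm H^{R+j}(\g,K;\pi\otimes F^\vee)=\Hom_K(\wedge^{R+j}\p\otimes F,\pi)
\]
consists of the maps $\omega_\eta$, and there is no cohomology in degrees below $R$.
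\end{itemize}

\subsection{Archimedean modular symbols}
Let $H_\BC$ be any connected algebraic subgroup of $G_\BC$ that is stable under $\theta$ and under $*$. It is reductive. Define $H$, $H_c$, $K_H$, $K_{H,\BC}$, $\p_H$ and $\p_{H,0}$ as for $G_\BC$. Put $d:=\dim H/K_H$, and fix a unit vector $\xi_H\in\wedge^d\p_{H,0}$.

\begin{dfn}
The \textbf{cohomological vector} of $\omega\in\mathrm H^d(\g,K;\pi\otimes F^\vee)$ is the $K_H$-homomorphism
\[
\Omega:\ F\rightarrow\tau,\quad f\mapsto\omega(\xi_H\otimes f).
\]
\end{dfn}

For a finite-dimensional representation $E$ of $H_\BC$, write $\Hom_H(\pi,E)$ for the space of \emph{continuous} $H$-homomorphisms.

\begin{dfn}
Let $E$ be a nonzero $H_\BC$-submodule of $F$, and let $T\in\Hom_H(\pi,E)$. The \textbf{archimedean modular symbol} of $T$ is the composition
\[
\wp_T:\ \mathrm H^d(\g,K;\pi\otimes F^\vee)\rightarrow \mathrm H^d(\h,K_H;\pi\otimes E^\vee)\xrightarrow{T}\mathrm H^d(\h,K_H;\BC)=\BC.
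\]
Explicitly, $\wp_T(\omega)=\tr(T\circ\Omega|_E)$.
\end{dfn}

In arithmetic applications $E$ is usually a character, and $T$ is the archimedean component of a period.

\subsection{The non-vanishing theorem and the period formula}
The modular symbol is zero when $\Omega=0$, which is a condition in finite-dimensional linear algebra. Our main result says that nothing else can force it to vanish.

\begin{thmd}\label{thm:main}
Let $\omega\in\mathrm H^d(\g,K;\pi\otimes F^\vee)$ be nonzero, and let $E$ be a nonzero $H_\BC$-submodule of $F$. Assume that
\begin{itemize}
\item[(a)] $d=R$; or
\item[(b)] $\pi$ is tempered and $\dim E=1$.
\end{itemize}
Then the following conditions are equivalent:
\begin{enumerate}
\item $\wp_T(\omega)\neq0$ for some $T\in\Hom_H(\pi,E)$;
\item the cohomological vector $\Omega$ is nonzero.
\end{enumerate}
In case {\rm(a)}, they hold if and only if $\p_H\cap\Ad_k\q=0$ for some $k\in K$.
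\end{thmd}

We do not assume that $H$ is spherical, or that the matrix coefficients of $\pi$ are integrable on $H$. The existence of $T$ is part of the assertion. Non-tempered representations in degrees above $R$ are not treated here.

To state the period formula, put
\[
\CX:=G_\BC/Q,\qquad \CY:=K_\BC Q/Q=KQ/Q,\qquad \CW:=H_\BC\times_{K_{H,\BC}}\CY,
\]
and consider the morphism
\be\label{eq:Pi}
\Pi:\ \CW\rightarrow\CX,\quad [h,y]\mapsto hy.
\ee
When $d=R$, the two varieties have the same dimension. Let $\deg\Pi\in\BN:=\{0,1,2,\dots\}$ be the number of points in a general fiber. The inner product on $\g$ defines Riemannian metrics on $H/K_H$ and $H_c/K_H$. Through $\g/\q=\bar\fu$, it also defines a $G_c$-invariant metric on $\CX$, and hence a metric on $\CY$. All volumes refer to these metrics.

\begin{thmd}\label{thm:exact}
Assume that $d=R$. Let $\Omega$ be the cohomological vector of $\omega_1$, let $E$ be an $H_\BC$-submodule of $F$, and put $\alpha:=\Omega|_E: E\rightarrow\pi$. Then
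\[
\int_{H/K_H}\tr_E\big(h\circ\alpha^*\circ\pi(h^{-1})\circ\alpha\big)\,dh
=\frac{2^d\vol(\CX)}{\vol(H_c/K_H)\vol(\CY)}\cdot\frac{\dim\tau\,\dim E}{\dim F}\cdot\deg\Pi.
\]
The integrand is non-negative, so the integral converges absolutely.
\end{thmd}

If $E$ is spanned by an $H$-fixed unit vector $f$, the integrand is $\la\pi(h^{-1})\Omega f,\Omega f\ra$. Thus Theorem \ref{thm:exact} evaluates the archimedean integral of Ichino and Ikeda \cite{II} on the cohomological vector. Its value depends on $\lambda$ and $E$ only through an explicit rational number.

Case (a) of Theorem \ref{thm:main} comes from the following theorem on test vectors.

\begin{thmd}\label{thm:test}
Assume that $\p_H\cap\Ad_k\q=0$ for some $k\in K$. Then for every finite-dimensional representation $E$ of $H_\BC$, the restriction map
\[
\Hom_H(\pi,E)\rightarrow\Hom_{K_H}(\tau,E)
\]
is surjective.
\end{thmd}

The hypothesis of Kazhdan and Mazur for $\GL_{n+1}\times\GL_n$ was proved by Sun \cite{Su2}. In \cite{Su3} he constructed equivariant functionals on cohomologically induced Harish-Chandra modules, and proved further non-vanishing hypotheses for symmetric subgroups. Earlier work on modular symbols includes the construction of Tong and Wang \cite{TW} for symmetric pairs and the vanishing theorem of Kobayashi and Oda \cite{KO}. For $\GL_{n+1}\times\GL_n$, archimedean period relations are proved in \cite{LLS}, and archimedean zeta integrals are computed explicitly in \cite{IM}. Prasanna and Venkatesh \cite{PV} make an assumption on the archimedean integrals of cohomological vectors, for pairs that include $\SO_n(\BC)\subset\SO_{n+1}(\BC)\times\SO_n(\BC)$. Example \ref{exam:complex} evaluates the integral for these pairs, in our normalizations. To our knowledge, none of the three theorems was known for a general $H$.

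Our starting point is Flensted-Jensen's integral formula for matrix coefficients \cite{FJ}, and the positivity that Sun extended in \cite{Su1} and applied in \cite{Su2}. When all smooth matrix coefficients are integrable on $H$ and $E$ is trivial, positivity already gives non-vanishing; this argument is Sun's. We add three ingredients. The first is a family of $K$-finite vectors that inserts a cut-off into the formula and preserves its positivity along $H$. The second is an estimate, based on the operator monotonicity of the square root, that passes from $\tau$ to all smooth vectors. The third is a change of variables that turns the integral over $H/K_H$ into an integral over $\CX$.

Section 2 proves the integral formula and the estimate. Section 3 uses them to construct continuous homomorphisms, and Section 4 carries out the change of variables. The three theorems are proved in Section 5, and Section 6 gives examples.

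\section{Matrix coefficients}
\subsection{Cut-off functions}
\begin{dfn}
A \textbf{cut-off datum} is a triple $(V,\ve,P)$, where $V$ is a finite-dimensional representation of $G_\BC$, $\ve\in V$ is a unit $Q$-eigenvector, and $P$ is the orthogonal projection onto an $H_\BC$-stable subspace. Its \textbf{cut-off function} is
\[
\varrho:\ \CX\rightarrow[0,1],\quad gQ\mapsto\frac{\|Pg\ve\|^2}{\|g\ve\|^2}.
\]
We say that $\varrho$ has \textbf{rank one} if $P$ can be chosen to have rank one.
\end{dfn}

Since $H_\BC^*=H_\BC$, the projection $P$ commutes with $H_\BC$. Hence $\varrho$ is $H_c$-invariant, and its zero set is an $H_\BC$-stable closed subvariety. Moreover, $\varrho$ is real analytic and semi-algebraic. For an $H_\BC$-submodule $E$ of $F$, write $P_E$ for the projection onto $E$, and $\varrho_E$ for the cut-off function of $(F,\ve_\lambda,P_E)$. Note that $\theta$ acts on $\CX$ and fixes every point of $\CY$.

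\begin{lemd}\label{lem:cut}
\noindent(a) Cut-off functions are preserved by products and by composition with $\theta$. So are those of rank one.

\noindent(b) Every $H_\BC$-stable closed subvariety of $\CX$ is the zero set of a cut-off function. If it is the support of a divisor, the function can be taken to have rank one.
\end{lemd}
\begin{proof}
For (a), take tensor products of data, or twist the action on $V$ by $\theta$.

For (b), recall that the sections of the line bundle attached to a dominant character $\nu$ are the functions $g\mapsto\la g\ve_\nu,f\ra$ with $f\in F_\nu$. Choose $\nu$ so that the subvariety is cut out by the sections that vanish on it. The corresponding vectors $f$ form an $H_\BC$-stable subspace, and we let $P$ be the projection onto it. If the subvariety is the support of a divisor, it is the zero set of one section of a line bundle, and we may assume that the bundle is $G_\BC$-equivariant after taking a power. As $H_\BC$ is connected, it preserves the divisor of this section. The section is therefore an $H_\BC$-eigenvector.
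\end{proof}

\subsection{An integral formula}
For a dominant character $\nu$, put
\[
\Delta_\nu(X,k):=\la e^Xk\ve_\nu,k\ve_\nu\ra=\|e^{X/2}k\ve_\nu\|^2>0\qquad(X\in\p_0,\ k\in K).
\]
The Haar measure of $K$ has total mass one.

\begin{prpd}\label{prop:formula}
For every cut-off datum $(V,\ve,P)$ there is a $K_H$-homomorphism $C_P:\tau\rightarrow A_\q(\lambda)$ such that
\be\label{eq:formula}
\la\pi(e^{-X})a,C_Pb\ra=\dim\tau\int_K\frac{\la a,k\vv\ra\la k\vv,b\ra}{\Delta_\lambda(X,k)\Delta_\delta(X,k)}\cdot\frac{\la e^XPk\ve,k\ve\ra}{\la e^Xk\ve,k\ve\ra}\,dk
\ee
for all $a,b\in\tau$ and $X\in\p_0$. If $P$ is the identity, then $C_P$ is the inclusion.
\end{prpd}

For $X\in\p_{H,0}$, the last quotient in \eqref{eq:formula} equals $\varrho(e^{X/2}kQ)$.

We prove the proposition with the standard model of the Zuckerman functor (see \cite{DV}, \cite[Chapter 6]{Wa1} and \cite[Chapters III and V]{KV}). View characters of $Q$ as characters of $\bar Q:=Q^*$ through the common Levi subgroup. Let
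\[
M:=\RU(\g)\otimes_{\RU(\bar\q)}\BC_{\lambda\delta},\qquad m_0:=1\otimes1,
\]
and regard the elements of $\BC[K_\BC]\otimes M$ as $M$-valued functions on $K$. The pair $(\fk,K\cap L)$ acts on this space by the tensor product of right translation with the action on $M$. The group $K$ acts by left translation, and $\g$ acts by
\[
(\xi.\phi)(k):=(\Ad_{k^{-1}}\xi).\phi(k).
\]
These two actions commute with that of $(\fk,K\cap L)$, and they give an identification
\be\label{eq:model}
A_\q(\lambda)=\mathrm H^S(\fk,K\cap L;\BC[K_\BC]\otimes M)
\ee
of $(\g,K)$-modules.

Fix a basis $Z_1,\dots,Z_S$ of $\fu\cap\fk$. Let $\gamma$ be the alternating $S$-form on $\fk/(\bar\q\cap\fk)$ with $\gamma(Z_1,\dots,Z_S)=1$. For $a\in\tau$, put
\[
\phi_a(k):=\la a,k\vv\ra\, m_0\qaq c_a:=\gamma\otimes\phi_a.
\]

\begin{lemd}\label{lem:cocycle}
\noindent(a) The cochain $c_a$ is a cocycle for \eqref{eq:model}, and $a\mapsto c_a$ is $K$-equivariant.

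\noindent(b) Let $M^*$ be the algebraic dual of $M$. If $\beta\in\BC[K_\BC]\otimes M^*$ is annihilated by $\fu\cap\fk$, then
\[
\ell_\beta:\ c\mapsto\int_K\beta(k)\big(c(Z_1,\dots,Z_S)(k)\big)\,dk
\]
induces a $K$-finite linear functional on $A_\q(\lambda)$.
\end{lemd}
\begin{proof}
Both $\phi_a$ and $\gamma$ are annihilated by $\bar\fu\cap\fk$, and $K\cap L$ acts on them by $\det_{\fu\cap\fk}$ and by its inverse. Hence $c_a$ is horizontal and invariant for $\bar\q\cap\fk$. Its differential has the same properties and has degree $S+1>\dim\fk/(\bar\q\cap\fk)$, so it is zero. The equivariance is clear. This proves (a).

The value of a coboundary at $(Z_1,\dots,Z_S)$ is a sum of terms $Z_i.\phi_i$ with $\phi_i\in\BC[K_\BC]\otimes M$. Indeed, the terms involving brackets add up to zero because $\fu\cap\fk$ is unimodular. The pairing by integration over $K$ is $\fk$-invariant, so $\ell_\beta$ vanishes on coboundaries. Finally, the left translates of $\beta$ span a finite-dimensional space. This proves (b).
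\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:formula}:}
A holomorphic germ $\psi$ at $1\in G_\BC$ satisfying $\psi(g\bar q)=(\lambda\delta)(\bar q)\psi(g)$, for $\bar q\in\bar Q$ near $1$, defines an element of $M^*$. Its value at $u.m_0$ is $(u\psi)(1)$, where $u\in\RU(\g)$ acts as a left invariant differential operator. The contragredient action on these germs is the differential of left translation.

For $b\in\tau$ and $k\in K_\BC$, define such a germ by
\[
\beta(k):\ g\mapsto\frac{\dim\tau\cdot\la k\vv,b\ra}{\la g^{-1}\ve_\lambda,\ve_\lambda\ra\la g^{-1}\ve_\delta,\ve_\delta\ra}\cdot\frac{\la g^{-1}k^{-1}Pk\ve,\ve\ra}{\la g^{-1}\ve,\ve\ra}.
\]
This expression does not change under $(k,g)\mapsto(kn,n^{-1}g)$ for $n\in\exp(\fu\cap\fk)$, since $n$ fixes $\vv$, $\ve$, $\ve_\lambda$ and $\ve_\delta$. So Lemma \ref{lem:cocycle} (b) applies to $\beta$.

If $P$ is the identity, Schur orthogonality gives $\ell_\beta(c_a)=\la a,b\ra$. Hence $a\mapsto[c_a]$ is injective. As $\tau$ has multiplicity one, we may rescale \eqref{eq:model} so that $[c_a]=a$.

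For general $P$, admissibility gives a unique vector $C_Pb\in A_\q(\lambda)$ with $\ell_\beta=\la\,\cdot\,,C_Pb\ra$. It is linear in $b$, and
\[
\la\pi(u)a,C_Pb\ra=\int_K\la a,k\vv\ra\,\beta(k)\big((\Ad_{k^{-1}}u).m_0\big)\,dk\qquad(u\in\RU(\g)).
\]
Thus the analytic functions
\[
g\mapsto\la\pi(g)a,C_Pb\ra\qaq g\mapsto\int_K\la a,k\vv\ra\,\beta(k)(k^{-1}gk)\,dk
\]
have the same Taylor series at $1$. Taking $g=e^{-X}$ proves \eqref{eq:formula} for small $X$. Both sides are real analytic on $\p_0$, so the identity holds for all $X$.

Since $G=\exp(\p_0)K$ and $\tau$ is cyclic, \eqref{eq:formula} determines $C_Pb$. Its right-hand side does not change when $X$, $a$ and $b$ are moved by an element of $K$ that commutes with $P$. Hence $C_P$ commutes with $K_H$. If $P$ is the identity, then $C_P$ commutes with $K$ and $\la a,C_Pb\ra=\la a,b\ra$, so $C_P$ is the inclusion. \qed

\subsection{Translates of the lowest $K$-type}
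Let $\|g\|$ be the operator norm of $g\in G_\BC$ in the sum of a fixed faithful representation and its dual. In every finite-dimensional representation, the operator norms of $g$ and $g^{-1}$ are bounded by a constant times a power of $\|g\|$.

\begin{prpd}\label{prop:translate}
Let $(V,\ve,P)$ be a cut-off datum with cut-off function $\varrho$. There are constants $C,m>0$ such that
\[
|\la\pi(e^{-X}g)a,C_Pb\ra|\leq C\|g\|^m\|a\|\int_K\frac{|\la k\vv,b\ra|\,\varrho(e^{X/2}kQ)^{1/2}}{\Delta_\lambda(X,k)\Delta_\delta(X,k)}\,dk
\]
for all $X\in\p_{H,0}$, $g\in G$ and $a,b\in\tau$.
\end{prpd}
\begin{proof}
Write $e^{-X}g=e^{-X'}k'$ with $X'\in\p_0$ and $k'\in K$. Then $e^{2X'}=e^X(gg^*)^{-1}e^X$. In a finite-dimensional representation, let $r$ be the larger of the operator norms of $g$ and $g^{-1}$. We have $r^{-2}e^{2X}\leq e^{2X'}\leq r^2e^{2X}$ as positive operators. The square root is operator monotone, and therefore
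\be\label{eq:loewner}
r^{-1}e^X\leq e^{X'}\leq re^X.
\ee
Applied to $F_\lambda$ and $F_\delta$, this bounds $\Delta_\nu(X',k)^{-1}$ by $r\Delta_\nu(X,k)^{-1}$ for $\nu=\lambda,\delta$. In $V$, put $z:=k\ve$. The Cauchy--Schwarz inequality for the form $\la e^{X'}\cdot,\cdot\ra$, followed by \eqref{eq:loewner}, gives
\[
\frac{|\la e^{X'}Pz,z\ra|}{\la e^{X'}z,z\ra}\leq\left(\frac{\la e^{X'}Pz,Pz\ra}{\la e^{X'}z,z\ra}\right)^{1/2}\leq r\left(\frac{\la e^{X}Pz,Pz\ra}{\la e^{X}z,z\ra}\right)^{1/2}=r\,\varrho(e^{X/2}kQ)^{1/2}.
\]
The last equality holds because $P$ commutes with $X$. Now apply \eqref{eq:formula} to $X'$, $k'a$ and $b$.
\end{proof}

\section{Continuous homomorphisms}
Under the diffeomorphism $X\mapsto e^XK_H$, the measure on $H/K_H$ becomes $J(X)\,dX$, where
\[
J(X):=\det\left(\frac{\sinh\ad X}{\ad X}\Big|_{\p_{H,0}}\right)\qquad(X\in\p_{H,0}).
\]
For $s\geq0$ and a non-negative continuous function $\Phi$ on $\p_{H,0}$, put
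\[
I_s(\Phi):=\int_{\p_{H,0}}e^{-s|X|}\Phi(X)J(X)\,dX.
\]

Let $E$ be a finite-dimensional representation of $H_\BC$, let $\alpha\in\Hom_{K_H}(E,\tau)$, and let $(V,\ve,P)$ be a cut-off datum with cut-off function $\varrho$. Define
\begin{align}
A(X)&:=\int_K\frac{\|e^{X/2}\alpha^*k\vv\|^2\,\varrho(e^{X/2}kQ)}{\Delta_\lambda(X,k)\Delta_\delta(X,k)}\,dk,\label{eq:A}\\
B(X)&:=\int_K\frac{\|e^{X}\alpha^*k\vv\|\,\varrho(e^{X/2}kQ)^{1/2}}{\Delta_\lambda(X,k)\Delta_\delta(X,k)}\,dk.\label{eq:B}
\end{align}

\begin{prpd}\label{prop:average}
Suppose that for some $j\in\BN$,
\[
\sup_{0<s\leq1}s^jI_s(B)<\infty\qaq\liminf_{s\to0^+}s^jI_s(A)>0.
\]
Then there exists $T\in\Hom_H(\pi,E)$ such that $\tr(T\circ\alpha)\neq0$.
\end{prpd}

For $\varphi\in\pi$ and $h\in H$, put
\[
c(\varphi,h):=h.\big((C_P\circ\alpha)^*\pi(h^{-1})\varphi\big)\in E.
\]
This depends only on $hK_H$, and
\be\label{eq:equiv}
c(\pi(h_0)\varphi,h_0h)=h_0.c(\varphi,h)\qquad(h_0\in H).
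\ee

\begin{lemd}\label{lem:c}
\noindent(a) For $X\in\p_{H,0}$, the trace of the endomorphism $f\mapsto c(\alpha f,e^X)$ of $E$ is $\dim\tau\cdot A(X)$.

\noindent(b) There are $C,m>0$ such that $\|c(\pi(g)a,e^X)\|\leq C\|g\|^m\|a\|B(X)$ for all $g\in G$, $a\in\tau$ and $X\in\p_{H,0}$.
\end{lemd}
\begin{proof}
For $f\in E$ we have
\[
\la c(\varphi,e^X),f\ra=\la\pi(e^{-X})\varphi,C_P\,\alpha\, e^Xf\ra\qaq\la k\vv,\alpha\, e^Xf\ra=\la e^X\alpha^*k\vv,f\ra.
\]
So (b) follows from Proposition \ref{prop:translate}. If $\{f_i\}$ is an orthonormal basis of $E$, then
\[
\sum_i\la\alpha f_i,k\vv\ra\la k\vv,\alpha\, e^Xf_i\ra=\la e^X\alpha^*k\vv,\alpha^*k\vv\ra.
\]
So (a) follows from \eqref{eq:formula}.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:average}:}
Let $|h|$ be the distance from $hK_H$ to the base point of $H/K_H$, so that $|e^X|=|X|$. Put
\[
\mathsf n(\varphi):=\sup_{0<s\leq1}s^j\int_{H/K_H}e^{-s|h|}\|c(\varphi,h)\|\,dh\qquad(\varphi\in\pi).
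\]
Fix a nonzero $a\in\tau$. By Lemma \ref{lem:c} (b), $\mathsf n(\pi(g)a)$ is bounded by a constant times $\|g\|^m$.

The Casselman--Wallach theorem implies that $\pi$ is algebraically irreducible over the Schwartz algebra of $G$ (see \cite[Section 11.8]{Wa2} and \cite{BK}). Thus every $\varphi\in\pi$ equals $\int_G\psi(g)\pi(g)a\,dg$ for a function $\psi$ that is integrable against all powers of $\|g\|$. It follows that $\mathsf n$ is finite on $\pi$. Being a supremum of continuous seminorms on a Fr\'echet space, it is a continuous seminorm.

The linear maps
\[
T_s:\ \pi\rightarrow E,\quad\varphi\mapsto s^j\int_{H/K_H}e^{-s|h|}c(\varphi,h)\,dh\qquad(0<s\leq1)
\]
are bounded by $\mathsf n$. Let $T$ be their pointwise limit along an ultrafilter on $(0,1]$ that converges to $0$. Then $T$ is continuous. By \eqref{eq:equiv} and the inequality $\big||h_0h|-|h|\big|\leq|h_0|$,
\[
\|h_0^{-1}.T_s(\pi(h_0)\varphi)-T_s(\varphi)\|\leq(e^{s|h_0|}-1)\,\mathsf n(\varphi).
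\]
Hence $T$ is $H$-equivariant. Finally, Lemma \ref{lem:c} (a) gives $\tr(T_s\circ\alpha)=\dim\tau\cdot s^jI_s(A)$, so $\tr(T\circ\alpha)>0$. \qed

\section{Integration over the flag variety}
\subsection{The differential of $\Pi$}
For $y=kQ\in\CY$ with $k\in K$, write $\q_y:=\Ad_k\q$. Since $\q_y$ is $\theta$-stable,
\[
\mathrm T_y\CX=\mathrm T_y\CY\oplus\CN_y,\qquad\text{where }\ \CN_y:=\p/(\q_y\cap\p)=\Ad_k(\bar\fu\cap\p).
\]
The tangent space of $\CW$ at $[1,y]$ is $\mathrm T_y\CY\oplus\p_H$. The differential of $\Pi$ at this point is the sum of the identity of $\mathrm T_y\CY$ and the orthogonal projection
\be\label{eq:dPi}
\p_H\rightarrow\CN_y,\qquad\text{whose kernel is }\ \fs_y:=\p_H\cap\q_y.
\ee

For the rest of this section let $d=R+j$ with $j\in\BN$, and let $\Omega$ be the cohomological vector of $\omega_\eta$. Define a regular function on $K_\BC$ by
\[
\sigma(k):=\la k(\varepsilon\wedge\eta),\xi_H\ra.
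\]
It is left $K_{H,\BC}$-invariant, and transforms on the right by a character of $K_\BC\cap Q$. Hence $|\sigma|(kQ):=|\sigma(k)|$, for $k\in K$, is a function on $\CY$, and
\[
\CW^\circ:=\{[h,y]\in\CW\,:\,|\sigma|(y)\neq0\}
\]
is an $H_\BC$-stable Zariski open subset. By \eqref{eq:omega},
\be\label{eq:Omega}
\Omega^*k\vv=\sigma(k)\,k\ve_\lambda\qquad(k\in K).
\ee
In particular, $\Omega\neq0$ if and only if $\sigma\neq0$.

\begin{lemd}\label{lem:sigma}
Let $y=kQ$ with $k\in K$.

\noindent(a) If \eqref{eq:dPi} is not surjective, then $\sigma(k)=0$. If it is surjective, then
\[
|\sigma(k)|=|\det(\p_H/\fs_y\rightarrow\CN_y)|\cdot|\la\xi_y,k\bar\eta\ra|,
\]
where $\xi_y$ is a unit vector of $\wedge^j\fs_y$.

\noindent(b) If $\Omega\neq0$, then $\Pi$ is dominant, and $\Omega|_E\neq0$ for every nonzero $H_\BC$-submodule $E$ of $F$.
\end{lemd}
\begin{proof}
Since $\xi_H$ is real, $\sigma(k)=\la\xi_H,k\bar\varepsilon\wedge k\bar\eta\ra$, and $k\bar\varepsilon$ spans $\wedge^R\CN_y$. This vanishes if a nonzero vector of $\CN_y$ is orthogonal to $\p_H$. Otherwise, expand it in an orthonormal basis of $\p_H$ whose last $j$ vectors span $\fs_y$. These vectors are orthogonal to $\CN_y$, and (a) follows.

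If $\Omega\neq0$, then $\Pi$ is a submersion on the nonempty set $\CW^\circ$, so it is dominant. The zero set of $\varrho_E$ is a proper $H_\BC$-stable subvariety of $\CX$, because $F$ is irreducible. It therefore does not contain $\CY$. Now (b) follows from \eqref{eq:Omega}.
\end{proof}

\subsection{A change of variables}
By Mostow's decomposition \cite{Mo}, the map $[u,X]\mapsto ue^{X/2}K_{H,\BC}$ is a diffeomorphism from $H_c\times_{K_H}\p_{H,0}$ onto $H_\BC/K_{H,\BC}$. Thus every point of $\CW$ has the form
\be\label{eq:coord}
w=[ue^{X/2},y]\qquad(u\in H_c,\ X\in\p_{H,0},\ y\in\CY),
\ee
and $(u,X,y)$ is unique up to the action of $K_H$. Put $|w|:=|X|$. Translation by $ue^{X/2}$ identifies $\mathrm T_w\CW$ with $\mathrm T_y\CY\oplus\p_H$. The Lebesgue measures of these inner product spaces define a measure $dw$ on $\CW$.

\begin{lemd}\label{lem:measure}
For every $H_c$-invariant non-negative continuous function $\Phi$ on $\CW$,
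\[
\int_\CW\Phi\,dw=2^{-d}\vol(H_c/K_H)\int_{\p_{H,0}}\int_\CY\Phi([e^{X/2},y])\,dy\,J(X)\,dX.
\]
\end{lemd}
\begin{proof}
It suffices to compute the Jacobian of Mostow's map at $[1,X]$. Take a tangent vector $\mathrm iX_1$ of $H_c/K_H$ and a tangent vector $X_2$ of $\p_{H,0}$, where $X_1,X_2\in\p_{H,0}$. After translation by $e^{-X/2}$, their images in $\h/(\h\cap\fk)=\p_H$ are
\[
\mathrm i\cosh(\tfrac12\ad X)X_1\qaq\frac{\sinh(\frac12\ad X)}{\ad X}X_2.
\]
As $2\cosh(t/2)\sinh(t/2)=\sinh t$, the Jacobian is $2^{-d}J(X)$.
\end{proof}

From now on in this section, assume that $\sigma\neq0$, and that either $j=0$ and $\eta=1$, or $\q$ is a Borel subalgebra. For $x\in\CX$, the fiber $\CW^\circ_x:=\CW^\circ\cap\Pi^{-1}(x)$ is a complex manifold of dimension $j$. We equip it with a holomorphic $j$-form $\vartheta$. In the first case, $\vartheta:=1$.

In the second case, put
\[
\fa:=\fl\cap\p,\qquad T_\BC:=\exp(\fl\cap\fk),\qquad N:=\exp\fu,\qquad\CX':=G_\BC/T_\BC N.
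\]
The variety $\CX'$ is a principal bundle over $\CX$ for the torus $\mathbb T:=Q/T_\BC N$, whose Lie algebra is $\fa$. The linear form $\la\,\cdot\,,\bar\eta\ra$ on $\wedge^j\fa$ defines a translation invariant $j$-form on each fiber $\CX'_x$, and $G_\BC$ preserves these forms. We let $\vartheta$ be their pull-back by the $H_\BC$-equivariant morphism
\[
\Pi':\ \CW\rightarrow\CX',\quad[h,kQ]\mapsto hk\,T_\BC N\qquad(k\in K_\BC).
\]

Write $|\vartheta|^2$ for the associated measure, normalized so that $|dz_1\wedge\dots\wedge dz_j|^2$ is the Lebesgue measure, and put
\[
\mathsf m_s(x):=\int_{\CW_x^\circ}e^{-s|w|}\,|\vartheta|^2\qquad(s\geq0).
\]

\begin{prpd}\label{prop:change}
Let $\phi$ be an $H_c$-invariant non-negative continuous function on $\CX$, and put
\[
A_\phi(X):=\int_K\frac{|\sigma(k)|^2\,\phi(e^{X/2}kQ)}{\Delta_\delta(X,k)}\,dk.
\]
Then for all $s\geq0$,
\[
I_s(A_\phi)=\frac{2^d}{\vol(H_c/K_H)\vol(\CY)}\int_\CX\phi(x)\,\mathsf m_s(x)\,dx.
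\]
\end{prpd}
\begin{proof}
Let $g\in G_\BC$ and $k\in K$, and write $gk=u'q$ with $u'\in G_c$ and $q\in Q$. The real Jacobian of $g:\CX\rightarrow\CX$ at $kQ$ is
\[
|{\det}_{\g/\q}(q)|^2=|\delta(q)|^{-2}=\|gk\ve_\delta\|^{-2}.
\]
For $g=ue^{X/2}$ this equals $\Delta_\delta(X,k)^{-1}$.

Consider the measure on $\CW^\circ$ given by integrating first over the fibers against $|\vartheta|^2$ and then over $\CX$. At $[1,y]$, the tangent space of the fiber is $\fs_y$, and $\vartheta(\xi_y)=\la\xi_y,k\bar\eta\ra$. So Lemma \ref{lem:sigma} (a) says that the density of this measure with respect to $dw$ is $|\sigma(k)|^2$ at that point. Since $\Pi$ is equivariant and $\vartheta$ is invariant, the density at the point \eqref{eq:coord} is $|\sigma(k)|^2\Delta_\delta(X,k)^{-1}$. Now integrate $e^{-s|w|}\phi(\Pi(w))$ against this measure, and apply Lemma \ref{lem:measure}.
\end{proof}

\subsection{Growth of the fibers}
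\begin{prpd}\label{prop:growth}
Assume that $\q$ is a Borel subalgebra and $\sigma\neq0$.

\noindent(a) The function $s^j\mathsf m_s(x)$ is bounded on $(0,1]\times\CX$.

\noindent(b) For every $x$ in the dense open set $\Pi(\CW^\circ)$, we have $\liminf_{s\to0^+}s^j\mathsf m_s(x)>0$.
\end{prpd}
\begin{proof}
Let $\mathsf v_x(r)$ be the measure of $\{w\in\CW_x^\circ:|w|\leq r\}$, so that
\[
\mathsf m_s(x)=s\int_0^\infty e^{-sr}\,\mathsf v_x(r)\,dr.
\]
We show that $\mathsf v_x(r)\leq Cr^j$ uniformly in $x$, and that $\liminf_{r\to\infty}r^{-j}\mathsf v_x(r)>0$ when $\CW^\circ_x$ is nonempty.

Choose a basis $t_1,\dots,t_n$ of the character group of $\mathbb T$. Identify $\CX'_x$ with $\mathbb T$ by means of a base point in the image of $G_c$. Through $\Pi'$, the $t_i$ become functions on $\CW_x^\circ$. The form $\vartheta$ is a fixed linear combination of the forms $\bigwedge_{i\in I}dt_i/t_i$ with $|I|=j$.

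Each $t_i$, as a character of $Q$, is a quotient of two dominant characters. Its absolute value at the point \eqref{eq:coord} is therefore a quotient of two numbers of the form $\|e^{X/2}k\ve_\nu\|$. Hence $\big|\log|t_i(w)|\big|\leq C|w|$ with $C$ independent of $x$. The maps
\[
(t_i)_{i\in I}:\ \CW^\circ_x\rightarrow(\BC^\times)^j
\]
belong to an algebraic family parametrized by the base point in $\CX'$. So the number of isolated points in their fibers is uniformly bounded. The annulus $\big|\log|t|\big|\leq Cr$ has measure $4\pi Cr$ for $|dt/t|^2$, and the upper bound follows.

For the lower bound, let $w=[h,y]\in\CW^\circ_x$. The stabilizer $H_x$ of $x$ in $H_\BC$ acts on $\CX'_x$ through a homomorphism $H_x\rightarrow\mathbb T$. Its Lie algebra is conjugate under $h$ to $(\h\cap\fk\cap\q_y)\oplus\fs_y$. The first summand maps to zero in $\fa$. By Lemma \ref{lem:sigma} (a), the second maps onto a $j$-dimensional subspace on which $\la\,\cdot\,,\bar\eta\ra$ is nonzero. A maximal torus of $H_x$ maps onto the identity component of the image. Hence there is a $j$-dimensional torus $T_1\subset H_x$ such that the orbit map
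\[
T_1\rightarrow\CW^\circ_x,\quad t\mapsto tw
\]
has finite fibers of constant size and pulls $\vartheta$ back to a nonzero invariant form.

If $g\in ue^{X/2}K_{H,\BC}$ with $u\in H_c$, then $\|g\theta(g)^{-1}\|=\|e^X\|$. It follows that $|tw|\leq C_w(1+\log\|t\|)$ for $t\in T_1$. The Haar measure of $\{t\in T_1:\log\|t\|\leq r\}$ is a positive multiple of $r^j$. This proves the lower bound.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:exact} and \ref{thm:test}}
When $E\subset F$ and $\alpha=\Omega|_E$, the identity \eqref{eq:Omega} gives $\alpha^*k\vv=\sigma(k)P_Ek\ve_\lambda$. The function \eqref{eq:A} is then
\be\label{eq:AA}
A=A_\phi\qquad\text{with }\ \phi=\varrho_E\cdot\varrho.
\ee

\subsection{The lowest degree}\

\smallskip
\noindent\textbf{Proof of Theorem \ref{thm:exact}:}
If $\sigma=0$, then $\Omega=0$. Also $\Pi$ is nowhere a submersion by Lemma \ref{lem:sigma} (a), so both sides vanish.

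Assume that $\sigma\neq0$, and take $P$ to be the identity. By Lemma \ref{lem:c} (a) and \eqref{eq:AA}, the integrand at $h=e^X$ is $\dim\tau\cdot A_{\varrho_E}(X)\geq0$. We have $\mathsf m_0(x)=\deg\Pi$ for almost all $x$, and Schur orthogonality on $G_c$ gives
\[
\int_\CX\varrho_E(x)\,dx=\vol(\CX)\,\frac{\dim E}{\dim F}.
\]
The theorem follows from Proposition \ref{prop:change} with $s=0$. \qed

\begin{lemd}\label{lem:decay}
Assume that $\p_H\cap\Ad_k\q=0$ for some $k\in K$. For every $b>0$ there is a cut-off function $\varrho$, not identically zero on $\CY$, and a constant $C$ such that
\[
\varrho(e^{X/2}y)\leq Ce^{-b|X|}\qquad\text{for all }X\in\p_{H,0},\ y\in\CY.
\]
\end{lemd}
\begin{proof}
We may assume that $d>0$. By \eqref{eq:dPi}, $\Pi$ is an immersion at some point, so it is generically finite onto the closure of its image. Let $\CX^\circ$ be the largest open subset of $\CX$ over which $\Pi$ is finite. It is $H_\BC$-stable and meets $\Pi(\CW)=H_\BC\CY$. Hence it meets $\CY$. By Lemma \ref{lem:cut}, there is a cut-off function $\varrho_1$ with zero set $\CX\setminus\CX^\circ$.

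Finite morphisms are proper, so $\{w\in\CW:\varrho_1(\Pi(w))\geq c\}$ is compact for every $c>0$. Therefore
\[
t\mapsto\sup\{\varrho_1(hy)\,:\,h\in\exp\p_{H,0},\ \|h\|\geq t,\ y\in\CY\}
\]
tends to zero as $t\to\infty$. This function is semi-algebraic, so it is $O(t^{-\epsilon})$ for some $\epsilon>0$ (see \cite[Section 2.6]{BCR}). Since $\log\|e^{X/2}\|$ is at least a positive multiple of $|X|$, a large power of $\varrho_1$ has the required property.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:test}:}
The trace pairing between $\Hom_{K_H}(\tau,E)$ and $\Hom_{K_H}(E,\tau)$ is perfect. So it suffices to find, for each nonzero $\alpha\in\Hom_{K_H}(E,\tau)$, some $T\in\Hom_H(\pi,E)$ with $\tr(T\circ\alpha)\neq0$.

The function $J$ and the factors in \eqref{eq:B} other than $\varrho$ grow at most exponentially in $|X|$, at a rate that does not depend on $\varrho$. By Lemma \ref{lem:decay}, we can choose $\varrho$ not identically zero on $\CY$ such that $I_0(B)<\infty$. The integrand of $A(0)$ is a product of two nonzero non-negative real analytic functions on the connected group $K$. Hence $A(0)>0$, and $I_s(A)\geq I_1(A)>0$ for $s\leq1$. Now apply Proposition \ref{prop:average} with $j=0$. \qed

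\medskip
\noindent\textbf{Proof of Theorem \ref{thm:main} in case (a):}
We may assume that $\omega=\omega_1$. Clearly (1) implies (2). By \eqref{eq:Omega} and Lemma \ref{lem:sigma} (a), condition (2) holds if and only if $\p_H\cap\Ad_k\q=0$ for some $k\in K$. If so, then $\Omega|_E\neq0$ by Lemma \ref{lem:sigma} (b), and Theorem \ref{thm:test} gives (1). \qed

\subsection{Tempered representations}
In this subsection $\q$ is a Borel subalgebra, $d=R+j$, $\omega=\omega_\eta$, and $\sigma\neq0$. When $j>0$, the integrals over $H/K_H$ diverge for every cut-off function that is not identically zero. We choose one for which $I_s(A)$ and $I_s(B)$ diverge at the same rate.

\begin{lemd}\label{lem:divisor}
The zero set of $|\sigma|$ on $\CY$ is contained in the support of an $H_\BC$-stable divisor of $\CX$.
\end{lemd}
\begin{proof}
Let $A_\BC$ be the torus with Lie algebra $\fa$. Put $\wh\CX:=G_\BC/A_\BC N$, and let $\wh\CY$ be the $K_\BC$-orbit of its base point. The torus $T_\BC$ acts on both from the right, with quotients $\CX$ and $\CY$. The elements of $T_\BC\cap A_\BC$ have order at most two, since $\theta$ both fixes and inverts them. So $\sigma^2$ descends to a $K_{H,\BC}$-invariant function on $\wh\CY$, which is a $T_\BC$-eigenfunction.

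At a point of $\wh\CY$ above $y$, the tangent space of $\wh\CX$ is the direct sum of that of $\wh\CY$ and $\CN_y$. The subspaces $\h\cap\fk$ and $\p_H$ map into the first and the second summand respectively. If $|\sigma|(y)\neq0$, then $\p_H$ maps onto $\CN_y$. Hence $H_\BC\wh\CY$ is dense in $\wh\CX$, and a general $H_\BC$-orbit in $\wh\CX$ has the same codimension as a general $K_{H,\BC}$-orbit in $\wh\CY$.

By the density, restriction defines an embedding of fields
\[
\BC(\wh\CX)^{H_\BC}\hookrightarrow\BC(\wh\CY)^{K_{H,\BC}}.
\]
By Rosenlicht's theorem \cite{Ro}, the transcendence degree of a field of invariants is the codimension of a general orbit. So this extension is algebraic. Let
\[
\sigma^{2m}+c_1\sigma^{2m-2}+\dots+c_m=0\qquad(c_m\neq0)
\]
be the minimal equation of $\sigma^2$. By its uniqueness, each nonzero $c_i$ is a $T_\BC$-eigenfunction. Thus its divisor is the pull-back of an $H_\BC$-stable divisor of $\CX$. Away from the supports of these divisors, all the $c_i$ are regular and $c_m$ does not vanish. The equation shows that $\sigma$ does not vanish there.
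\end{proof}

\begin{lemd}\label{lem:concave}
Let $E$ be a one-dimensional $H_\BC$-submodule of $F$. There is a nonzero cut-off function $\varrho$ and a constant $C$ such that
\[
\varrho(e^{X/2}kQ)^{1/2}\leq C\,|\sigma(k)|\,\|P_Ek\ve_\lambda\|\qquad\text{for all }X\in\p_{H,0},\ k\in K.
\]
\end{lemd}
\begin{proof}
Let $\CD$ be the union of the zero set of $\varrho_E$ and the support given by Lemma \ref{lem:divisor}. It is the support of an $H_\BC$-stable divisor. By Lemma \ref{lem:cut}, it is the zero set of a cut-off function $\varrho_1$ of rank one, and $\varrho_2:=\varrho_1\cdot(\varrho_1\circ\theta)$ also has rank one. Let $(V,\ve,P)$ be a datum of rank one for $\varrho_2$.

Let $X\in\p_{H,0}$ and $y=kQ\in\CY$. If $\varrho_2(y)\neq0$, then $\log\|Pe^{tX}k\ve\|$ is affine in $t\in\BR$, while $\log\|e^{tX}k\ve\|$ is convex. So $t\mapsto\log\varrho_2(e^{tX}y)$ is concave. It is also even, because $\theta(e^{tX}y)=e^{-tX}y$. Hence
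\[
\varrho_2(e^{X/2}y)\leq\varrho_2(y).
\]
If $\varrho_2(y)=0$, both sides vanish.

On the compact set $\CY$, the zero set of $|\sigma|^2\varrho_E$ is contained in that of $\varrho_2$. By the \L ojasiewicz inequality \cite[Section 2.6]{BCR}, $\varrho_2^n\leq C^2|\sigma|^2\varrho_E$ on $\CY$ for some $n\geq 1$ and some $C$. Take $\varrho:=\varrho_2^n$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main} in case (b):}
Only the implication from (2) to (1) needs a proof. We may take $\q$ to be a Borel subalgebra, and then $\sigma\neq0$ by \eqref{eq:Omega}. Put $\alpha:=\Omega|_E$, and let $\varrho$ be as in Lemma \ref{lem:concave}. For $X\in\p_{H,0}$, the element $e^X$ acts on $E$ by a positive scalar. Therefore
\[
\|e^XP_Ek\ve_\lambda\|\cdot\|P_Ek\ve_\lambda\|=\|P_Ee^{X/2}k\ve_\lambda\|^2\leq\Delta_\lambda(X,k).
\]
Together with Lemma \ref{lem:concave}, this gives
\[
B(X)\leq C\int_K\frac{|\sigma(k)|^2}{\Delta_\delta(X,k)}\,dk=C\,A_1(X).
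\]
By Propositions \ref{prop:change} and \ref{prop:growth} (a), $s^jI_s(B)$ is bounded on $(0,1]$.

The function $\varrho_E\cdot\varrho$ is positive almost everywhere on $\CX$. By \eqref{eq:AA}, Propositions \ref{prop:change} and \ref{prop:growth} (b), and Fatou's lemma, we have $\liminf_{s\to0^+}s^jI_s(A)>0$. Proposition \ref{prop:average} now provides $T\in\Hom_H(\pi,E)$ with $\wp_T(\omega)=\tr(T\circ\alpha)\neq0$. \qed

\section{Examples}
The first example illustrates the normalizations.

\begin{exampled}
Let $G=\mathrm{SL}_2(\BR)$ with the inner product $\tr(\xi_1\xi_2^*)$ on $\g$. Let $H$ be the group of positive diagonal matrices, and let $\pi$ be a discrete series representation of weight two. Then $F=\BC$ and $\|\Omega\|^2=1/2$. The left-hand side in Theorem \ref{thm:exact} is
\[
\frac12\int_\BR\frac{\sqrt2\,dt}{\cosh^2t}=\sqrt2.
\]
On the right-hand side, $\CY$ is a point, $\vol(\CX)/\vol(H_c)=1/(2\sqrt2)$, and $\deg\Pi=2$.
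\end{exampled}

\begin{exampled}\label{exam:complex}
Let $H\subset G$ be connected complex reductive groups, viewed as real groups. Suppose that $H$ has an open orbit with finite stabilizers on the flag variety $\mathcal B$ of $G$. We have $G_\BC=G\times G$, with $\theta$ exchanging the factors. For tempered $\pi$, the variety $\CX$ is $\mathcal B\times\mathcal B$, the subvariety $\CY$ is the diagonal, and $d=\dim_\BC H=\dim_\BC\mathcal B=R$. The morphism \eqref{eq:Pi} becomes
\[
H\times\mathcal B\rightarrow\mathcal B\times\mathcal B,\quad(h,y)\mapsto(hy,y).
\]
So $\deg\Pi$ is the order of a stabilizer in the open orbit.

This applies, with $\deg\Pi=1$, to the pairs
\[
\GL_n(\BC)\subset\GL_{n+1}(\BC)\times\GL_n(\BC)\qaq\SO_n(\BC)\subset\SO_{n+1}(\BC)\times\SO_n(\BC).
\]
For them, $\dim\Hom_H(\pi,E)\leq1$ when $E$ is a character \cite{SZ}. Hence for every character $E$ of $H_\BC$ that occurs in $F$, this space is one-dimensional, and its generator has a nonzero modular symbol. Theorem \ref{thm:exact} gives the value of the period integral for all $n$ and all $\lambda$.
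\end{exampled}

\begin{exampled}
Let $G$ be the identity component of $\GL_{2n}(\BR)$, and let $H_\BC=\GL_n(\BC)$ be the upper left block. Let $Q$ be the stabilizer of a maximal isotropic subspace for the standard quadratic form, so that $\pi$ is of Speh type. Then $d=R=n(n+1)/2$. The group $H_\BC$ acts simply transitively on the graphs of invertible $n\times n$ matrices, which form an open subset of the Grassmannian $\CX$. This subset meets $\CY$ in one $\SO_n(\BC)$-orbit, so $\deg\Pi=1$. Thus every nonzero $H_\BC$-submodule $E$ of $F$ admits a nonzero modular symbol. For $n\geq2$, the representation $\pi$ is not tempered and the subgroup $H_\BC$ is not spherical.
\end{exampled}

\begin{thebibliography}{CSW3}

\bibitem[BK]{BK} J. Bernstein and B. Kr\"otz, \textit{Smooth Fr\'echet globalizations of Harish-Chandra modules}, Israel J. Math. 199 (2014).

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \textit{Real Algebraic Geometry}, Springer, 1998.

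\bibitem[BW]{BW} A. Borel and N. Wallach, \textit{Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups}, second edition, Amer. Math. Soc., 2000.

\bibitem[CSW1]{CSW1} F. Chen, B. Sun and C. Wang, \textit{Formal manifolds: foundations}, arXiv:2401.01535.

\bibitem[CSW2]{CSW2} F. Chen, B. Sun and C. Wang, \textit{Lie pairs and formal Lie groups}, arXiv:2604.25616.

\bibitem[CSW3]{CSW3} F. Chen, B. Sun and C. Wang, \textit{Representations of formal Lie groups and Lie pairs}, arXiv:2609.20547.

\bibitem[DV]{DV} M. Duflo and M. Vergne, \textit{Sur le foncteur de Zuckerman}, C. R. Acad. Sci. Paris S\'er. I Math. 304 (1987).

\bibitem[FJ]{FJ} M. Flensted-Jensen, \textit{Discrete series for semisimple symmetric spaces}, Ann. of Math. 111 (1980).

\bibitem[II]{II} A. Ichino and T. Ikeda, \textit{On the periods of automorphic forms on special orthogonal groups and the Gross--Prasad conjecture}, Geom. Funct. Anal. 19 (2010).

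\bibitem[IM]{IM} T. Ishii and T. Miyazaki, \textit{Calculus of archimedean Rankin--Selberg integrals with recurrence relations}, Represent. Theory 26 (2022).

\bibitem[KV]{KV} A. Knapp and D. Vogan, \textit{Cohomological Induction and Unitary Representations}, Princeton University Press, 1995.

\bibitem[KO]{KO} T. Kobayashi and T. Oda, \textit{A vanishing theorem for modular symbols on locally symmetric spaces}, Comment. Math. Helv. 73 (1998).

\bibitem[LLS]{LLS} J.-S. Li, D. Liu and B. Sun, \textit{Period relations for Rankin--Selberg convolutions for $\GL(n)\times\GL(n-1)$}, Compos. Math. 160 (2024).

\bibitem[Mo]{Mo} G. D. Mostow, \textit{Some new decomposition theorems for semi-simple groups}, Mem. Amer. Math. Soc. 14 (1955).

\bibitem[PV]{PV} K. Prasanna and A. Venkatesh, \textit{Automorphic cohomology, motivic cohomology, and the adjoint $L$-function}, Ast\'erisque 428 (2021).

\bibitem[Ro]{Ro} M. Rosenlicht, \textit{Some basic theorems on algebraic groups}, Amer. J. Math. 78 (1956).

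\bibitem[Su1]{Su1} B. Sun, \textit{Positivity of matrix coefficients of representations with real infinitesimal characters}, Israel J. Math. 170 (2009).

\bibitem[Su2]{Su2} B. Sun, \textit{The nonvanishing hypothesis at infinity for Rankin--Selberg convolutions}, J. Amer. Math. Soc. 30 (2017).

\bibitem[Su3]{Su3} B. Sun, \textit{Cohomologically induced distinguished representations and cohomological test vectors}, Duke Math. J. 168 (2019).

\bibitem[SZ]{SZ} B. Sun and C.-B. Zhu, \textit{Multiplicity one theorems: the Archimedean case}, Ann. of Math. 175 (2012).

\bibitem[TW]{TW} Y. L. Tong and S. P. Wang, \textit{Geometric realization of discrete series for semisimple symmetric spaces}, Invent. Math. 96 (1989).

\bibitem[Vo]{Vo} D. Vogan, \textit{Unitarizability of certain series of representations}, Ann. of Math. 120 (1984).

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \textit{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).

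\bibitem[Wa1]{Wa1} N. Wallach, \textit{Real Reductive Groups I}, Academic Press, 1988.

\bibitem[Wa2]{Wa2} N. Wallach, \textit{Real Reductive Groups II}, Academic Press, 1992.

\end{thebibliography}

\end{document}
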